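\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\one}{\mathbf{1}}

\title{The Reliability Function of Positive Discrete\\ Memoryless Channels with Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reliability function $F(R)$ of a channel with noiseless feedback is the best exponent of the error probability among fixed-length codes of rate $R$. Determining it below the critical rate has been an open problem since the 1960s. We characterize it at every rate, zero included, for every discrete memoryless channel with positive transition probabilities. We define a deterministic $k$-round game whose moves are distributions on single letters, and prove that it gives $F(R)$ up to an error of $O(k^{-1/12})$. It follows that the limit defining $F(R)$ exists, that $F(R)$ can be computed to any precision, and that a bounded number of feedback transmissions suffices to approach it. The characterization is not a closed formula. We use it to exhibit a channel for which the straight-line bound of Shannon, Gallager and Berlekamp is not tight.

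The optimal error probability obeys a recurrence in which a minimum is taken over sums. Our analysis resembles the approach that Kulik and Shachnai developed for randomized branching: the recurrence is read as a controlled walk, followed under a changed measure, and counted by the method of types.
\end{abstract}

\section{Introduction}\label{sec:intro}

A sender wishes to convey one of $M$ equally likely messages by $n$ uses of a discrete memoryless channel $W$, with finite input and output alphabets $\X$ and $\Y$. She sees each output letter before she chooses the next input. In every step the code assigns a letter $x_j$ to each message $j$, and the letter of the true message is sent. The output $y$ multiplies the likelihood of $j$ by $W(y|x_j)$. At the end the receiver names a most likely message. The least average error probability is therefore $P_e(n,M)=\Pi_n(\one)/M$, where $\one=(1,\dots,1)$ and, for $p\in\mathbb{R}_{>0}^M$,
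\begin{equation}\label{eq:rec}
\begin{aligned}
\Pi_n(p)&=\min_{x\in\X^M}\ \sum_{y\in\Y}\Pi_{n-1}\big(p_1W(y|x_1),\dots,p_MW(y|x_M)\big),\\
\Pi_0(p)&=\sum_j p_j-\max_j p_j .
\end{aligned}
\end{equation}

Write $F(n,M)=-\frac1n\ln P_e(n,M)$. The \emph{reliability function} at rate $R$ is the limit of $F(n,M)$ along $M\approx e^{nR}$, usually defined as a $\limsup$. Above the critical rate it equals the sphere-packing exponent. Below that rate the question goes back to Berlekamp's thesis \cite{Ber64}. For a general channel we know of no earlier proof that the limit exists there, and of no algorithm that approximates it. The usual subadditivity argument fails, because concatenating two codes adds their error probabilities instead of multiplying them.

\subsection{Our Results}

Throughout, $W$ is \emph{positive}: $W(y|x)>0$ for all $x,y$. Fix an integer $\Lambda\ge1$ with $W(y|x)\ge e^{-\Lambda}$. Then $|\Y|\le e^\Lambda$ and the capacity is at most $\Lambda$, so we consider rates $R\in[0,\Lambda]$. We write $W_x=W(\cdot|x)$, $D(\cdot\|\cdot)$ for divergence and $\Ent$ for entropy, in nats. For a distribution $P$ on $\X\times\Y$ whose $\Y$-marginal is $\delta$, put
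\[
u(P)=\sum_{x,y}P(x,y)\ln\frac{W(y|x)}{\delta(y)}\ \in[-\Lambda,\Lambda].
\]

\subsubsection{The game}

\begin{definition}\label{def:game}
The \emph{$k$-round game at rate $R$} is played by an encoder and an adversary. A position is a finite list of \emph{items}. An item is either an \emph{atom}, which has a level $\ell\in\mathbb{R}$, or a \emph{cloud} $(\ell,r)$, which has a level $\ell$ and a rate $r\ge0$. The first position is the single cloud $(0,R+1/k)$. A round has three steps.
\begin{enumerate}
\item The encoder assigns a letter $x\in\X$ to each atom and a distribution $Q$ on $\X$ to each cloud.
\item The adversary picks a distribution $\delta$ on $\Y$. The level of an atom with letter $x$ drops by $D(\delta\|W_x)/k$.
\item The adversary deletes all clouds and creates at most $k^4$ new items, each a child of a deleted cloud. A child of a cloud $(\ell,r)$ with distribution $Q$ is either an atom of level $\ell$, or a cloud
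\[
\Big(\ell+\frac{u(P)}k,\ \ r-\frac{D(P\|Q\times\delta)}k\Big),
\]
where $P$ is any distribution with $\Y$-marginal $\delta$ for which the new rate is nonnegative.
\end{enumerate}
The \emph{score} of the last position is the maximum of the second highest atom level and of the numbers $\ell+r$ over all clouds. Absent terms count as $-\infty$. Let $\val_k(R)$ be the infimum, over strategies of the encoder, of the supremum of the scores that the adversary can reach. Put $\Gamma_k(R)=R-\val_k(R)$.
\end{definition}

An atom stands for one message. A cloud stands for $e^{nr}$ messages of about equal likelihood. The game itself involves no block length and no chance. All levels stay in $[-\Lambda,\Lambda]$, and a position has at most $k^5$ items. The adversary can always keep a cloud by taking $P=Q\times\delta$, so $|\val_k(R)|\le2\Lambda+1$.

\begin{theorem}\label{thm:main}
There are constants $C$ and $k_0$, computable from $\Lambda$ and $|\X|$, with the following property. If $k\ge k_0$, $R\in[0,\Lambda]$, $n\ge2k^3$, $M\ge k^k$ and $|\frac1n\ln M-R|\le\frac1{3k}$, then
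\[
|F(n,M)-\Gamma_k(R)|\le Ck^{-1/12}.
\]
\end{theorem}

\subsubsection{Consequences}

\begin{corollary}\label{cor:main}
Let $R\in[0,\Lambda]$.
\begin{enumerate}
\item[(a)] The limit $F(R)=\lim_k\Gamma_k(R)$ exists, and $|F(R)-\Gamma_k(R)|\le Ck^{-1/12}$ for $k\ge k_0$. Moreover $F(n,M_n)\to F(R)$ whenever $M_n\to\infty$ and $\frac1n\ln M_n\to R$.
\item[(b)] There is an algorithm that, given a positive rational $W$ and rationals $R$ and $\eta>0$, outputs $F(R)$ to within $\eta$.
\item[(c)] The exponent $F(R)-O(k^{-1/12})$ is attained by codes in which the outputs are fed back at only $k-1$ moments.
\item[(d)] If $R\le R'\le\Lambda$, then $0\le F(R)-F(R')=O(\sqrt{R'-R})$.
\end{enumerate}
\end{corollary}

Recall Gallager's function and the sphere-packing exponent,
\[
E_0(\rho)=-\ln\min_Q\sum_y\Big(\sum_xQ(x)W(y|x)^{\frac1{1+\rho}}\Big)^{1+\rho},\qquad E_{sp}(R)=\sup_{\rho\ge0}\,[E_0(\rho)-\rho R].
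\]
The classical upper bound at low rates is the \emph{straight-line bound} \cite{SGB67,Ber64},
\[
E_{sl}(R)=\inf_{0<\theta\le1}\,[\theta E_{sp}(R/\theta)+(1-\theta)F(0)].
\]
It is natural to ask whether feedback always attains it. The game shows that it does not.

\begin{theorem}\label{thm:line}
There are a positive channel and a rate $R>0$ with $F(R)<E_{sl}(R)$.
\end{theorem}

\subsection{Recurrences, Tilted Walks and Types}

Kulik and Shachnai \cite{KS20} studied recurrences of the form $p(b,k)=\min_j\sum_i\gamma^j_i\,p(b-b^j_i,k-k^j_i)$. They read such a recurrence as a random walk in which a controller picks the term $j$. They then follow the walk under a second probability measure and price the change by the method of types. The exponent turns out to be the worst \emph{branching number} of a term, a quantity defined by minimizing a divergence.

The recurrence \eqref{eq:rec} has the same shape, our analysis has similar ingredients, and we borrow the name ``branching number''. There are two new difficulties. The state has exponentially many coordinates, and the best change of measure depends on the state. The first is met by clouds and atoms, and the second by the game.

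To turn a strategy into a code, we cut the transmission into $k$ blocks and give the messages of each cloud random codewords. Types describe what happens to all but $O(k)$ messages of a cloud. The exceptions become atoms. An exceptional message may gain $O(1/k)$ in level, but it does so only once, so these errors do not add up.

To turn a code into a strategy, we let the encoder maintain a \emph{shadow}: a state $p$ of \eqref{eq:rec} in which every item is represented by its own set of messages. For each weighting $t$ of the items we define a branching number $g(t)$. In the game, the encoder can force the weighted average of the items down at speed $g(t)$. In the shadow, a change of measure lets the weighted average of the representatives fall at speed at most $g(t)$, without increasing $\Pi$. By putting weight on the items that run ahead of their representatives, the encoder keeps the whole position below the shadow.

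\subsection{Related Work}

The sphere-packing bound with feedback is due to Dobrushin \cite{Dob62} for symmetric channels. For general channels it was sketched by Augustin \cite{Aug78} and proved by Nakibo\u{g}lu \cite{Nak19}. With Gallager's random coding bound \cite{Gal65}, it determines $F$ above the critical rate. The closest work below that rate concerns special channels or gives bounds. Berlekamp \cite{Ber64} found the zero-rate exponent of the binary symmetric channel; see also \cite{Bur22}. Zigangirov \cite{Zig70}, D'yachkov \cite{Dya75} and Burnashev \cite{Bur88} gave lower bounds, which for symmetric channels meet the sphere-packing bound on a longer interval. Codes of variable length behave differently, and their exponent is known \cite{Bur76}. Boche and Deppe \cite{BD21} proved non-computability results for the reliability function without feedback, over a class of channels that allows zero entries.

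For a fixed number of messages, our problem is a case of active hypothesis testing \cite{NAV13}. Exponents of this kind have been described by limits of batched games \cite{KTH22} and by a differential game \cite{Vij25}. Such descriptions have one coordinate per hypothesis, so they do not reach positive rates.

Several of our tools are classical. Keeping a position close to a shadow is the extremal aiming of Krasovskii and Subbotin \cite{KrS88}, and is akin to approachability \cite{Bla56,Vie92}. We aim with exponential weights \cite{FS97}. Changing the order of a power mean from one sub-block to the next is an idea of Augustin \cite{Aug78}. Random codes with short lists go back to Elias \cite{Eli57}.

\subsection{Organization}

Section~\ref{sec:warm} examines one round of the game and defines branching numbers. Section~\ref{sec:line} applies Corollary~\ref{cor:main} to prove Theorem~\ref{thm:line}. Section~\ref{sec:proof}, which does not depend on Section~\ref{sec:line}, proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:disc} lists what remains open.

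\section{Warm-up: One Round of the Game}\label{sec:warm}

For a distribution $Q$ on $\X$ and an \emph{order} $\beta\in(0,\infty]$, define the means
\[
m_\beta(Q,y)=\Big(\sum_xQ(x)W(y|x)^{1/\beta}\Big)^{\beta}\quad(\beta<\infty),\qquad m_\infty(Q,y)=\prod_xW(y|x)^{Q(x)} .
\]
They lie in $[e^{-\Lambda},1]$. We use Hoeffding's lemma \cite{Hoe63}: if a random variable $X$ lies in an interval of length $\Delta$, then $\ln\mathbb{E}e^{\nu X}\le\nu\,\mathbb{E}X+\nu^2\Delta^2/8$.

\begin{lemma}\label{lem:gibbs}
Let $0<\beta<\infty$.
\begin{enumerate}
\item[(i)] For every $\delta$, the maximum of $u(P)-\beta D(P\|Q\times\delta)$ over all $P$ with $\Y$-marginal $\delta$ equals $\sum_y\delta(y)\ln\frac{m_\beta(Q,y)}{\delta(y)}$.
\item[(ii)] For every positive function $m$ on $\Y$, $\max_\delta\sum_y\delta(y)\ln\frac{m(y)}{\delta(y)}=\ln\sum_ym(y)$.
\item[(iii)] $\ln m_\beta(Q,y)\le\ln m_\infty(Q,y)+\Lambda^2/(8\beta)$.
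\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_y(x)$ be proportional to $Q(x)W(y|x)^{1/\beta}$. Then
\[
u(P)-\beta D(P\|Q\times\delta)=\sum_y\delta(y)\Big[\ln\frac{m_\beta(Q,y)}{\delta(y)}-\beta D\big(P(\cdot|y)\,\|\,Q_y\big)\Big],
\]
which gives (i). In (ii), the right side exceeds the sum on the left by the divergence of $\delta$ from the normalization of $m$. Part (iii) is Hoeffding's lemma for $X=\ln W(y|x)$ and $\nu=1/\beta$.
\end{proof}

\begin{definition}
A \emph{configuration} is a finite set $I$ in which each $i$ is marked as an atom or a cloud and has an order $\beta_i\in(0,\infty]$. An \emph{assignment} gives each $i$ a distribution $Q_i$ on $\X$, which is a point mass if $i$ is an atom. The \emph{branching number} of a distribution $t$ on $I$ is
\[
g(t)=-\ln\ \min_{(Q_i)}\ \sum_{y}\prod_{i\in I}m_{\beta_i}(Q_i,y)^{t_i}.
\]
\end{definition}

The minimum is attained, by compactness. Suppose the encoder plays a minimizing assignment and the adversary answers $\delta$. Define the \emph{progress} of $i$ as
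\begin{equation}\label{eq:progress}
a_i=\frac1k\sum_y\delta(y)\ln\frac{m_{\beta_i}(Q_i,y)}{\delta(y)}\ \in\Big[-\frac\Lambda k,\frac\Lambda k\Big].
\end{equation}
For an atom, $a_i$ is exactly the change of its level. For a cloud of finite order, Lemma~\ref{lem:gibbs}(i) says that $\ell+\beta_ir$ grows by at most $a_i$ from the cloud to any child cloud. By Lemma~\ref{lem:gibbs}(ii), whatever $\delta$ is,
\begin{equation}\label{eq:aim}
\sum_it_ia_i\le-g(t)/k .
\end{equation}

\section{Application to the Straight-Line Bound}\label{sec:line}

Upper bounds on $F$ now come from strategies of the adversary. Let
\[
\Ch=\max_{x,x'}\,\min_\delta\,\max\{D(\delta\|W_x),D(\delta\|W_{x'})\}
\]
be the largest Chernoff information between two inputs.

\begin{lemma}\label{lem:adv}
For every $\rho'>0$ and $R\in[0,\Lambda]$,
\[
F(R)\le E:=\max\Big\{\Ch-\rho'R,\ \max_{0\le\rho\le\rho'}[E_0(\rho)-\rho R]\Big\}.
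\]
\end{lemma}

\begin{proof}
The adversary keeps a single cloud for as long as he can. Suppose the encoder plays $Q$. Consider the distributions $P$ whose $\X$-marginal is supported in the support of $Q$. On this compact convex set, $J(P)=D(P\|Q\times P_\Y)$ and $J(P)-u(P)=D(P\|Q\times W)\ge0$ are continuous and convex. By Lemma~\ref{lem:gibbs}(i) and (ii), $\min_P[(1+\rho)J(P)-u(P)]\le E_0(\rho)$. The minimax theorem, applied to $J-u+\rho(J-R)$, gives one $P$ with
\begin{equation}\label{eq:move}
J(P)-u(P)+\rho\,(J(P)-R)\le E\qquad\text{for all }\rho\in[0,\rho'].
\end{equation}
In particular $J(P)\le J_0:=R+E/\rho'$. While the rate of the cloud is at least $J_0/k$, the adversary plays $\delta=P_\Y$ and keeps the child given by $P$.

If this lasts for all $k$ rounds, then summing \eqref{eq:move} with $\rho=0$ shows that the score is at least $R-E$. Otherwise the rate is below $J_0/k$ after some $\theta k<k$ rounds. Summing \eqref{eq:move} with $\rho=\rho'$ shows that the level is then
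\[
\ell\ge R+\rho'(1-\theta)R-\theta E-O(1/k).
\]
The adversary replaces the cloud by two atoms of level $\ell$. In each later round he picks $\delta$ so that neither drops by more than $\Ch/k$. The score is at least $\ell-(1-\theta)\Ch\ge R-E-O(1/k)$. Hence $\Gamma_k(R)\le E+O(1/k)$, and Corollary~\ref{cor:main}(a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $q$ be large and $\Y=[q]^2$. In this proof $O(1)$ denotes an absolute constant. Let $U$ be uniform on $\Y$, and let $U_a$ be uniform on $\{a\}\times[q]$. The channel has two families of inputs. For each $y\in\Y$ there is a \emph{point input} with output law $(1-q^{-2})\one_y+q^{-2}U$. For each $a\in[q]$ there is a \emph{row input} with output law $(1-q^{-5})U_a+q^{-5}U$.

\emph{Gallager's function.} Put $\lambda=1/(1+\rho)$. By convexity,
\[
\sum_y\Big(\sum_xQ(x)W(y|x)^\lambda\Big)^{1+\rho}\ge q^{-2\rho}\min_x\Big(\sum_yW(y|x)^\lambda\Big)^{1+\rho},
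\]
with equality when $Q$ is uniform on the family that attains the minimum. Up to constant factors, the last inner sum is $\max\{1,q^{2-4\lambda}\}$ for a point input and $\max\{q^{1-\lambda},q^{2-7\lambda}\}$ for a row input. Thus
\[
E_0(\rho)=\max\{\min(2\rho,2),\,\rho\}\cdot\ln q+O(1)\qquad(0\le\rho\le5).
\]

\emph{The upper bound.} We claim that $\Ch\le3\ln q$. For two row inputs $a\ne a'$, take $\delta=(U_a+U_{a'})/2$. Both divergences are at most $\frac12\ln(q^{-1}/q^{-7})=3\ln q$. For a point input and the row input $a$, or for two point inputs, take $\delta=U_a$. Its divergence from a point input is at most $\ln(q^{-1}/q^{-4})=3\ln q$, and from the row input $a$ it is at most $\ln2$. Lemma~\ref{lem:adv} with $R=\frac12\ln q$ and $\rho'=3$ now gives
\[
F(R)\le\tfrac32\ln q+O(1).
\]

\emph{The straight line.} Gallager's expurgated bound \cite{Gal65} states that, even without feedback, the exponent $-\sum_{x,x'}Q(x)Q(x')\ln\sum_y\sqrt{W(y|x)W(y|x')}$ is achievable at rate zero for every $Q$. For distinct row inputs the sum over $y$ is at most $3q^{-3}$. Taking $Q$ uniform on the row inputs gives $F(0)\ge3\ln q-O(1)$. Also, for all $R'\ge0$,
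\[
E_{sp}(R')\ge\tfrac23\big(E_0(1)-R'\big)+\tfrac13\big(E_0(5)-5R'\big)=3\ln q-\tfrac73R'-O(1).
\]
Hence $E_{sl}(R)\ge3\ln q-\frac73R-O(1)=\frac{11}6\ln q-O(1)$, which exceeds $F(R)$ for large $q$.
\end{proof}

\section{The Analysis of the Recurrence}\label{sec:proof}

In this section $k$ is sufficiently large and $R\in[0,\Lambda]$. The threshold on $k$ and all implied constants depend only on $\Lambda$ and $|\X|$. They arise from explicit inequalities and are computable. We put $\eps=k^{-1/12}$. Theorem~\ref{thm:main} follows from two lemmas, one for each direction.

\begin{lemma}\label{lem:code}
Let $n=kb$ with an integer $b\ge k^2$, and let $\frac1n\ln M\le R+\frac1{2k}$. Then there is a code that uses feedback only between $k$ blocks of length $b$, and whose error probability $P_e$ satisfies $\frac1n\ln(MP_e)\le\val_k(R)+O(1/k)$.
\end{lemma}

\begin{lemma}\label{lem:strategy}
Let $n=kb$ with an integer $b\ge k^2$. Let $M\ge k^k$ and $R-\eps^2\le\frac1n\ln M\le\Lambda+1$. Then $\val_k(R)\le\frac1n\ln\Pi_n(\one)+O(\eps)$.
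\end{lemma}

We prove Lemma~\ref{lem:code} in Section~\ref{sec:code}. Section~\ref{sec:tilt} supplies the change of measure, and Section~\ref{sec:strategy} uses it to prove Lemma~\ref{lem:strategy}. Section~\ref{sec:finish} combines the two lemmas.

\subsection{Types: From Strategies to Codes}\label{sec:code}

We use three standard facts about types of length $b$ \cite{CK11}.
\begin{itemize}
\item There are at most $T=(b+1)^{|\X||\Y|}$ joint types.
\item At most $e^{b\Ent(\delta)}$ words have type $\delta$.
\item If $y$ has type $\delta$ and the letters of $x$ are drawn independently from $Q$, then $(x,y)$ has joint type $P$ with probability at most $e^{-bD(P\|Q\times\delta)}$.
\end{itemize}
Put $\theta=b/(8k)$. Since $k\le\sqrt b$, we have $\theta\ge\sqrt b/8$, and so $k^4T\le e^{\theta/2}$.

\begin{lemma}\label{lem:list}
For every finite set $G$ and every $Q$, the members of $G$ can be given codewords in $\X^b$ with the following property. For each $y\in\Y^b$, of type $\delta$ say, one can remove at most $32\Lambda k$ \emph{exceptional} members so that, for every $P$, at most $|G|\exp(2\theta-bD(P\|Q\times\delta))$ of the remaining codewords have joint type $P$ with $y$.
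\end{lemma}

\begin{proof}
Draw all letters independently from $Q$. A sum of independent indicators with mean at most $\mu$ reaches an integer $v\geq1$ with probability at most $\mu^v/v!\le(e\mu/v)^v$.

Fix $y$ and put $\mu_P=|G|e^{-bD(P\|Q\times\delta)}$. Call a member exceptional if its joint type $P$ has $\mu_P<e^{-\theta}$. The expected number of exceptional members is at most $Te^{-\theta}\le e^{-\theta/2}$. So there are $32\Lambda k$ or more of them with probability at most $e^{-16\Lambda k\theta}=e^{-2\Lambda b}$.

For any other $P$, let $v=\lceil\mu_Pe^{2\theta}\rceil\ge e^\theta$. The type $P$ occurs $v$ or more times with probability at most $e^{(1-2\theta)v}\le\exp(-e^\theta)$. The union bound over all $y$ and $P$ is $e^{\Lambda b}\big(e^{-2\Lambda b}+T\exp(-e^\theta)\big)<1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Fix a strategy of the encoder that keeps the score at most $\val_k(R)+1/k$. Sender and receiver play one round of the game per block, and they derive the adversary's moves from the outputs.

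Suppose the first $s$ output blocks have types $\delta_1,\dots,\delta_s$, and let $w_j$ be their probability under message $j$. Put
\[
z_j=\frac1n\Big(\ln w_j+b\sum_{i\le s}\Ent(\delta_i)\Big).
\]
In a block where the codeword of $j$ has joint type $P$ with the output, $z_j$ grows by exactly $u(P)/k$. We maintain a partition of the messages, with one nonempty part for each item of the current position, such that:
\begin{enumerate}
\item[(A)] the part of an atom of level $\ell$ is one message $j$, and $z_j\le\ell+s/k^2+\Lambda/k$;
\item[(C)] the part $G$ of a cloud $(\ell,r)$ has $\frac1n\ln|G|\le r-\frac{k-s}{2k^2}$, and $z_j\le\ell+s/k^2$ for all $j\in G$.
\end{enumerate}
For $s=0$ this holds by the assumption on $M$.

In the next block, the message of an atom sends the letter that the strategy assigns to the atom, $b$ times. The messages of a cloud send the codewords of Lemma~\ref{lem:list} for its distribution $Q$. Let the output have type $\delta$, and let the adversary play $\delta$. For an existing atom, $z_j$ and $\ell$ both drop by $D(\delta\|W_x)/k$, so (A) persists. For each exceptional message of a cloud the adversary creates an atom. It satisfies (A) because $u\le\Lambda$.

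Group the other messages by their cloud and their joint type $P$. A nonempty group defines a candidate child $(\ell',r')=(\ell+u(P)/k,\ r-D(P\|Q\times\delta)/k)$. Its members satisfy $z_j\le\ell'+s/k^2$. Since $n/(2k^2)=4\theta$, the logarithm of its size is at most
\[
n\Big(r'-\frac{k-s-1}{2k^2}\Big)-2\theta .
\]
In particular $r'>0$, so the child is legal.

Among the candidates with the same value of $\lfloor k^2\ell'\rfloor$, the adversary creates only one, of largest rate. Its part is the union of their groups. There are at most $k^4T\le e^{2\theta}$ groups, so (C) holds for $s+1$. Every round thus creates $O(k^2)$ clouds and $O(k^3)$ atoms, which is within the limit of $k^4$.

At the end the receiver names the message of a highest atom, or any message if there is no atom. Let $S$ be the score. By (A) and (C), the total likelihood of the other messages is at most
\[
k^5\exp\Big(n\Big(S+\frac{\Lambda+1}k\Big)-b\sum_{i\le k}\Ent(\delta_i)\Big).
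\]
The sum of $e^{-b\Ent(\delta)}$ over all words in $\Y^b$ is at most $T$. Summing over all outputs gives
\[
MP_e\le k^5\,T^k\exp\big(n(\val_k(R)+(\Lambda+2)/k)\big).
\]
Finally, $\frac1n\ln(k^5T^k)=O(1/k)$ because $b\ge k^2$.
\end{proof}

\subsection{The Tilted Walk}\label{sec:tilt}

Products of vectors are taken coordinatewise. Fix a configuration $I$ and nonempty sets $G_i$ of messages, where $G_i$ is a singleton if $i$ is an atom. For a positive vector $f$ let
\[
Z_i(f)=\Big(\frac1{|G_i|}\sum_{j\in G_i}f_j^{1/\beta_i}\Big)^{\beta_i},
\]
which is read as the geometric mean if $\beta_i=\infty$. Each $Z_i$ is monotone and homogeneous of degree one. The function $\Pi_N$ is homogeneous of degree one as well. The next lemma is the counterpart of \eqref{eq:aim} for the recurrence.

\begin{lemma}\label{lem:tilt}
Let $N\ge b$, let $p$ and $f$ be positive vectors, and let $t$ be a distribution on $I$. There is a vector $\mu$ with entries in $[e^{-2\Lambda b},e^{2\Lambda b}]$ such that
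\[
\Pi_{N-b}(p\mu)\le\Pi_N(p)\qquad\text{and}\qquad\sum_it_i\ln\frac{Z_i(f\mu)}{Z_i(f)}\ge-b\,g(t).
\]
\end{lemma}

\begin{proof}
Unroll \eqref{eq:rec} for $b$ steps, with minimizing choices. This gives a feedback code of length $b$. Let $w(y)$ be its vector of likelihoods for a word $y$ of length at most $b$. Then
\[
\Pi_N(p)=\sum_{y\in\Y^b}\Pi_{N-b}(p\,w(y)).
\]
Put $\omega(y)=\prod_i\big(Z_i(fw(y))/Z_i(f)\big)^{t_i}$.

Let $y$ have length less than $b$. Draw $j\in G_i$ with probability proportional to $(f_jw_j(y))^{1/\beta_i}$, which means uniformly if $\beta_i=\infty$. Let $Q_i$ be the law of the letter that $j$ sends after $y$. It is a point mass if $i$ is an atom. For each $c\in\Y$,
\[
Z_i(fw(yc))=Z_i(fw(y))\cdot m_{\beta_i}(Q_i,c).
\]
Hence $\sum_c\omega(yc)\ge e^{-g(t)}\omega(y)$. By induction, $\Omega:=\sum_{y\in\Y^b}\omega(y)\ge e^{-bg(t)}$.

The numbers $\omega(y)/\Omega$ form a probability distribution on $\Y^b$. So some $y\in\Y^b$ satisfies
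\[
\Pi_{N-b}(p\,w(y))\le\Pi_N(p)\,\omega(y)/\Omega .
\]
Take $\mu=w(y)\,\Omega/\omega(y)$. By homogeneity, $\Pi_{N-b}(p\mu)\le\Pi_N(p)$, and the sum in the statement equals $\ln\Omega$. All the numbers $w_j(\cdot)$ and $\omega(\cdot)$ lie in $[e^{-\Lambda b},1]$, and $|\Y|^b\le e^{\Lambda b}$. Hence $1\le\Omega/\omega(y)\le e^{2\Lambda b}$, which bounds the entries of $\mu$.
\end{proof}

\subsection{From Codes to Strategies}\label{sec:strategy}

We now prove Lemma~\ref{lem:strategy} by describing a strategy of the encoder. Let $K=\lceil\sqrt k\rceil$ and $h=K/k$, so that $\eps^6\le h\le2\eps^6$. Split the rounds into at most $K$ \emph{epochs} of at most $K$ consecutive rounds each.

The encoder keeps a shadow $p$, initially $\one$, and updates it once per round by Lemma~\ref{lem:tilt}. Here $N$ is $b$ times the number of rounds not yet completed. The final shadow therefore satisfies
\begin{equation}\label{eq:shadow}
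\Pi_0(p)\le\Pi_n(\one).
\end{equation}

A difference of rates is converted into a difference of levels by the function
\[
\chi(x)=\eps x+\eps^{-3}\max\{x+\eps^2,0\}^2 .
\]
It is convex and increasing, with $\chi'\ge\eps$. We need four more properties, all of them immediate.
\begin{enumerate}
\item[(P1)] $\chi(x+\xi)\le\chi(x)+\chi'(x)\xi+\eps^{-3}\xi^2$.
\item[(P2)] $\chi'(x)\ge1/\eps$ for $x\ge-\eps^2/2$, and $\chi'(x)=O(k^{1/4})$ for $x\le\Lambda+1$.
\item[(P3)] $\chi(x)\le11\eps$ for $x\le2\eps^2$.
\item[(P4)] $\chi(x)\ge\max\{x,0\}-2\Lambda\eps$ for $x\ge-\Lambda-1$.
\end{enumerate}

\paragraph{The invariant.} Let $\zeta_s=11\eps+C_1s\eps h$, where the constant $C_1$ is fixed below. After $s$ epochs every item has a set of messages, its \emph{partner}. The partners are pairwise disjoint and satisfy the following.
\begin{enumerate}
\item[(A)] The partner of an atom of level $\ell$ is one message $j$, and $\ell-\frac1n\ln p_j\le\zeta_s+3\Lambda\eps$.
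\item[(C)] The partner $G$ of a cloud $(\ell,r)$ comes with numbers $\ell^*$ and $r^*\in[0,\Lambda+1]$ such that
\[
\tfrac1n\ln p_j\ge\ell^*\ \ (j\in G),\qquad|G|\ge2k^{6(K-s)}e^{nr^*},\qquad\ell-\ell^*+\chi(r-r^*)\le\zeta_s .
\]
\end{enumerate}
Note that always $|r-r^*|\le\Lambda+1$.

For $s=0$, let $G$ contain all messages, and take $\ell^*=0$ and $r^*=\frac1n\ln(M/(2k^{6K}))$. As $2k^{6K}\le k^k\le M$ and $n\ge k^3$, we have $r^*\ge0$ and $r^*\ge\frac1n\ln M-1/k$. Hence $r-r^*\le\eps^2+2/k\le2\eps^2$, and (C) follows from (P3).

\paragraph{Playing an epoch.} Assume the invariant after $s<K$ epochs. Let $I$ be the set of current items. If $I$ is empty, the score will be $-\infty$ and there is nothing to prove. Use a subscript $i$ for the data of item $i$ at this moment.

For a cloud $i$ put $x_i=r_i-r_i^*$ and $\gamma_i=\chi'(x_i)$. Call the cloud \emph{large} if $r_i^*\ge\eps^2/2$, and \emph{small} otherwise. For a small cloud $x_i\ge-\eps^2/2$, so $\gamma_i\ge1/\eps$ by (P2). We make $I$ a configuration by setting $\beta_i=\gamma_i$ for large clouds, and $\beta_i=\infty$ for small clouds and for atoms. The sets $G_i$ are the partners.

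During the epoch, let $f$ be the coordinatewise ratio of the shadow to its value at the start of the epoch. Let $B_i=\frac1n\ln Z_i(f)$, and let $A_i$ be the sum of the progress \eqref{eq:progress} of $i$ over the rounds played in the epoch so far. In each round the encoder does the following.
\begin{enumerate}
\item She takes $t_i$ proportional to $\exp(\nu(A_i-B_i))$, where $\nu=k^{3/4}$, and finds an assignment $(Q_i)$ that attains $g(t)$.
\item She gives each atom $i\in I$ the letter of $Q_i$. She gives $Q_i$ to the cloud $i$ and to all clouds descended from it. Atoms born during the epoch get arbitrary letters.
\item She multiplies $p$ and $f$ by the vector $\mu$ that Lemma~\ref{lem:tilt} provides for $t$.
\end{enumerate}

In one round $A_i-B_i$ changes by some $d_i$ with $|d_i|\le3\Lambda/k$. By \eqref{eq:aim} and Lemma~\ref{lem:tilt}, $\sum_it_id_i\le0$. By Hoeffding's lemma, $\ln\sum_i\exp(\nu(A_i-B_i))$ grows by at most $5\nu^2\Lambda^2/k^2$ per round. It starts at $\ln|I|\le5\ln k$. So at the end of the epoch, for every $i\in I$,
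\begin{equation}\label{eq:hedge}
A_i-B_i\le\frac{5\ln k}\nu+\frac{5\nu\Lambda^2K}{k^2}=O(\eps h).
\end{equation}
We also have $|A_i|\le\Lambda h$, and all the numbers $\frac1n\ln f_j$ and $B_i$ lie in $[-2\Lambda h,2\Lambda h]$.

\paragraph{Selecting messages.} For each cloud $i\in I$ we find a set $G_i'\subseteq G_i$ and a number $\sigma_i$ such that, with $\varphi_i=\min_{j\in G_i'}\frac1n\ln f_j$,
\begin{equation}\label{eq:select}
\varphi_i-\gamma_i\sigma_i\ge B_i-O(\eps h),\qquad0\le\sigma_i\le\min\{5\Lambda h/\eps,\ r_i^*\},\qquad|G_i'|\ge\eps|G_i|e^{-n\sigma_i}.
\end{equation}

If $i$ is small, let $G_i'$ consist of $\lceil\eps|G_i|\rceil$ members with the largest $f_j$, and let $\sigma_i=0$. Here $B_i$ is the average of $\frac1n\ln f_j$ over $G_i$. Less than an $\eps$ fraction of these numbers exceed $\varphi_i$, each by at most $4\Lambda h$. So $B_i\le\varphi_i+4\Lambda\eps h$, as required.

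If $i$ is large, split $G_i$ into at most $6\Lambda n$ classes according to $\lfloor\ln f_j\rfloor$. Let $G_i'$ be a class with the largest sum of $f_j^{1/\gamma_i}$, and let $\sigma_i=\frac1n\ln(|G_i|/|G_i'|)$. Then
\[
|G_i'|\,e^{(n\varphi_i+1)/\gamma_i}\ge\frac{|G_i|\,e^{nB_i/\gamma_i}}{6\Lambda n},\qquad\text{so}\qquad\varphi_i-\gamma_i\sigma_i\ge B_i-\frac{1+\gamma_i\ln(6\Lambda n)}n .
\]
The last fraction is $O(\eps h)$, by (P2) and $n\ge k^3$. It follows that $\gamma_i\sigma_i\le4\Lambda h+O(\eps h)\le5\Lambda h$. Since $\gamma_i\ge\eps$, we get $\sigma_i\le5\Lambda h/\eps\le10\Lambda\eps^5\le\eps^2/2\le r_i^*$. This proves \eqref{eq:select}.

\paragraph{Restoring the invariant.} An atom of $I$ keeps its partner. Its level has changed by $A_i$, and $\frac1n\ln p_j$ has changed by $B_i$. So (A) for $s+1$ follows from \eqref{eq:hedge}, if $C_1$ is large enough.

Every other item descends from a cloud $i\in I$, and there are at most $k^5$ such items. By (C) and \eqref{eq:select}, $|G_i'|\ge2\eps k^{6(K-s)}e^{n(r_i^*-\sigma_i)}\ge k^5$. So $G_i'$ contains $k^5$ disjoint subsets, each of size at least
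\[
\frac{|G_i'|}{2k^5}\ge2k^{6(K-s-1)}e^{n(r_i^*-\sigma_i)} .
\]
Give each descendant of $i$ its own subset. An atom keeps just one member of it.

Consider a descendant atom, with level $\ell$ and partner $j$. We have $\ell\le\ell_i+\Lambda h$ and $\frac1n\ln p_j\ge\ell_i^*-2\Lambda h$. By (C) and (P4), $\ell_i-\ell_i^*\le\zeta_s+2\Lambda\eps$. Since $3h\le\eps$, (A) holds.

Consider a descendant cloud $(\ell,r)$. Set $\ell^*=\ell_i^*+\varphi_i$ and $r^*=r_i^*-\sigma_i$. The first two conditions of (C) hold by construction. For the third, let $\tau=r_i-r\ge0$. Apply Lemma~\ref{lem:gibbs}(i) with $\beta=\gamma_i$ to each round along the line of descent. If $i$ is small, apply also Lemma~\ref{lem:gibbs}(iii), with $\gamma_i\ge1/\eps$. Summing gives
\begin{equation}\label{eq:desc}
\ell-\ell_i-\gamma_i\tau\le A_i+\Lambda^2\eps h .
\end{equation}
This remains true with $\tau'=\min\{\tau,2\Lambda h/\eps\}$ in place of $\tau$. Indeed, if $\tau'<\tau$, then $\ell-\ell_i-\gamma_i\tau'\le\Lambda h-2\Lambda h\le A_i$. By the monotonicity of $\chi$ and (P1),
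\begin{align*}
\ell-\ell^*+\chi(r-r^*)&\le\ell-\ell_i^*-\varphi_i+\chi(x_i-\tau'+\sigma_i)\\
&\le\big[\ell_i-\ell_i^*+\chi(x_i)\big]+\big[\ell-\ell_i-\gamma_i\tau'\big]-\big[\varphi_i-\gamma_i\sigma_i\big]+\eps^{-3}(\sigma_i-\tau')^2\\
&\le\zeta_s+A_i-B_i+O(\eps h)+25\Lambda^2h^2\eps^{-5}\\
&\le\zeta_s+O(\eps h).
\end{align*}
The third line uses (C), \eqref{eq:desc} and \eqref{eq:select}. The fourth uses \eqref{eq:hedge} and $h\le2\eps^6$. None of the implied constants depends on $C_1$. So a large enough $C_1$ gives (C) for $s+1$.

\paragraph{The score.} After the last epoch $\zeta_s=O(\eps)$, because $Kh\le4$. Any two atoms have distinct partners $j,j'$, and $\Pi_0(p)\ge\min\{p_j,p_{j'}\}$. By (A), the second highest atom level is at most $\frac1n\ln\Pi_0(p)+O(\eps)$.

For a cloud, $\Pi_0(p)\ge(|G|-1)e^{n\ell^*}\ge e^{n(\ell^*+r^*)}$. By (C) and (P4),
\[
\ell+r\le\ell^*+r^*+\zeta_s+2\Lambda\eps\le\tfrac1n\ln\Pi_0(p)+O(\eps).
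\]
Together with \eqref{eq:shadow}, this bounds the score by $\frac1n\ln\Pi_n(\one)+O(\eps)$ against every adversary. Lemma~\ref{lem:strategy} is proved. \qed

\subsection{Combining the Two Directions}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_-\le n\le n_+$ be the nearest multiples of $k$. Both are at least $k^3$, and
\[
\Big|\frac{\ln M}{n_\pm}-R\Big|\le\frac1{3k}+\frac{\Lambda+1}{k^2}\le\frac1{2k}.
\]
Lemma~\ref{lem:code} gives $F(n_-,M)\ge\Gamma_k(R)-O(1/k)$. Lemma~\ref{lem:strategy} gives $F(n_+,M)\le\Gamma_k(R)+O(\eps)$. The error probability $P_e(n,M)$ does not increase with $n$, so
\[
n_-F(n_-,M)\le nF(n,M)\le n_+F(n_+,M).
\]
The theorem follows, since $n_\pm/n=1+O(k^{-2})$ and $\Gamma_k(R)=O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) Take a sequence $M_n$ as in the statement. For each $k\ge k_0$, Theorem~\ref{thm:main} applies to all large $n$. So both $\liminf F(n,M_n)$ and $\limsup F(n,M_n)$ lie within $Ck^{-1/12}$ of $\Gamma_k(R)$. Let $k\to\infty$.

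(b) Compute $\Lambda$, $C$ and $k_0$, and pick $k\ge k_0$ with $4Ck^{-1/12}\le\eta$. Let $n=2k^3$. Pick an integer $M\ge k^k$ with $|\frac1n\ln M-R|\le\frac1{3k}$; one exists because $k\ln k<n/(3k)$. Evaluate $P_e(n,M)$ exactly from \eqref{eq:rec}. By Theorem~\ref{thm:main} and (a), $F(n,M)$ is within $\eta/2$ of $F(R)$.

(c) Use the codes of Lemma~\ref{lem:code}, of length $n_-$, and apply (a).

(d) Discarding the messages with the largest error probabilities shows that $P_e(n,M)$ is nondecreasing in $M$. Hence $F$ is nonincreasing. Also $0\le F\le\Lambda$, since $\Pi_n(\one)\ge(M-1)e^{-\Lambda n}$. So we may assume that $R'-R$ is small and positive. Take $k=\lfloor(2(R'-R))^{-6}\rfloor$, so that $R'-R\le\eps^2/2$ and $\eps=O(\sqrt{R'-R})$. Apply Lemma~\ref{lem:strategy} at rate $R'$ to a sequence $M_n\to\infty$ with $\frac1n\ln M_n\to R$. In the limit $\val_k(R')\le R-F(R)+O(\eps)$, so $\Gamma_k(R')\ge F(R)-O(\eps)$. Now apply (a) at rate $R'$.
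\end{proof}

\section{Discussion}\label{sec:disc}

We have described the feedback reliability function of every positive channel by a game on single-letter distributions, with an effective error bound. Three questions are left open.

\begin{itemize}
\item \emph{Zero entries.} Our proof needs $W>0$. If an output can rule out a message in one step, then levels no longer move at bounded speed, and the estimate \eqref{eq:hedge} fails. The game would have to let the encoder react at once to such an event.

\item \emph{Closed forms.} We do not know whether the limit of $\Gamma_k(R)$ reduces, for every channel, to an optimization problem of fixed dimension. Theorem~\ref{thm:line} rules out the classical candidate. We also do not know whether $F$ is always convex.

\item \emph{Efficiency.} The exponent $1/12$ has not been optimized, and the algorithm of Corollary~\ref{cor:main}(b) is far from practical. It would be interesting to find the true loss incurred by using feedback only $k$ times, and the complexity of approximating $F(R)$.
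\end{itemize}

\end{document}
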